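\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\II}{\mathbb I}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ext}{\mathcal E}
\newcommand{\Mbar}{\overline{\mathcal M}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\Int}{int}

\title[Gromov compactness for generalized complex manifolds]{Gromov compactness and a Hartogs theorem for generalized complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

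\begin{document}

\begin{abstract}
We prove Gromov compactness in the symplectic locus of a compact generalized complex manifold, with no hypothesis on the singularities along which the type changes. The proof applies to every Poisson manifold: the modular flow produces an almost complex structure for which it costs infinite area to reach the degeneracy locus. The symplectic locus therefore has Gromov--Witten invariants and Lagrangian Floer homology. We deduce a Hartogs theorem: a Poisson structure on $\R^{2n}$, $n\geq 2$, which is standard outside a compact set is symplectic everywhere. We also show that no overtwisted contact manifold has a Poisson filling. Thus the relative $h$-principle fails, for Poisson and for generalized complex structures, in every even dimension greater than two.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Generalized complex geometry \cite{Hitchin,Gualtieri} contains both complex and symplectic geometry, and one would like to carry the main tools of each into it. On the complex side this has largely been done. Bailey \cite{Bailey} proved that a generalized complex manifold is locally the product of a symplectic manifold and a holomorphic Poisson manifold. Bailey and Gualtieri \cite{BG} assembled these local models into a holomorphic structure, defined up to Morita equivalence, on the symplectic groupoid of the underlying real Poisson structure $P$. They proposed this object as a setting for quantization and for the study of branes.

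The main tool on the symplectic side is Gromov's theory of pseudoholomorphic curves \cite{Gromov}. It is also what one needs for the instanton corrections in the topological sigma model of a generalized complex manifold \cite{KL}. The obstacle is compactness. Even when $M$ is closed, the \emph{symplectic locus} $U$, where $P$ is invertible, is usually not, and curves may run off towards the \emph{degeneracy locus} $D=M\setminus U$. For stable structures \cite{CGstable} and for log-symplectic structures, a normal form along $D$ gives $U$ cylindrical ends, and the usual theory applies. Symplectic methods have been used in these cases in \cite{Alboresi,Kirchhoff,CW}. In general there is no such normal form. Already in dimension four, every germ of a plane curve, reduced or not, occurs as a germ of $D$.

We show that no normal form is needed.

\begin{thm}\label{main}
Let $(M,P)$ be a Poisson manifold of even dimension, for example a generalized complex manifold, whose degeneracy locus $D$ is compact. Then the symplectic locus $U$ has a compatible almost complex structure $J$ with the following property. For every neighbourhood $O$ of $D$ and every $E>0$ there is a smaller neighbourhood $O'$, such that no compact connected $J$-holomorphic curve of area at most $E$, with boundary outside $O$, meets both $M\setminus O$ and $O'$.
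\end{thm}

When $M$ is closed, it follows that Gromov's compactness theorem holds for the curves which meet a given compact subset of $U$. We use this to define Gromov--Witten invariants of $(M,P)$ and to prove an Arnold inequality for Lagrangian branes in $U$.

The theorem also restricts the way in which a Poisson structure can degenerate. We say that a compact Poisson manifold has \emph{convex boundary} if it is symplectic near the boundary, with a Liouville vector field pointing outwards. The boundary is then a contact manifold, and we speak of a \emph{Poisson filling}.

\begin{thm}\label{hartogs}
Let $M$ be a compact connected Poisson manifold of dimension $2n\geq4$ with convex boundary. Suppose that one boundary component is the standard contact sphere or, more generally, the boundary of the product of a disc with a Liouville domain. Then $M$ is symplectic and its boundary is connected.

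In particular, a Poisson structure on $\R^{2n}$, $n\geq2$, which is standard outside a compact set is symplectic everywhere.
\end{thm}

So type change can never be created inside a Darboux ball. All boundary conditions of the next kind have no Poisson solution at all.

\begin{thm}\label{overtwisted}
Let $M$ be a compact Poisson manifold of dimension $2n\geq4$, with empty or convex boundary. Then no closed hypersurface of contact type in the symplectic locus is overtwisted.

Consequently there is a symplectic germ along $S^{2n-1}\subset\R^{2n}$ which extends over the ball as a nondegenerate $2$-form, but not as a Poisson structure, and hence not as a generalized complex structure.
\end{thm}

The proof of Theorem \ref{main} has two parts. In Section \ref{modular section} we take for $h$ the logarithm of the symplectic volume density. This function is infinite along $D$, but its Hamiltonian vector field is the modular vector field of $P$, which is smooth on all of $M$. Its flow is therefore uniformly slow. In Section \ref{barrier section} we show that the levels of any function with slow flow form a barrier: for a suitable $J$, the area of a curve is at least proportional to the variation of the function along it. Section \ref{compactness section} combines these facts and constructs the invariants. Section \ref{rigidity section} proves Theorems \ref{hartogs} and \ref{overtwisted}, and a version of McDuff's theorem on rational and ruled surfaces. Section \ref{examples section} contains examples.

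\begin{rem}(Earlier ideas)
That holomorphic spheres limit the oscillation of a Hamiltonian without fast periodic orbits is due to Hofer and Viterbo \cite{HV}. Their argument takes place in a manifold where compactness is already known, whereas we use the Hamiltonian to produce it. Confinement of curves by many thin layers is the idea behind Groman's intermittently bounded geometry \cite{Groman}, and we borrow his method of comparing two almost complex structures. Stretching along hypersurfaces not of contact type was studied by Fish and Hofer \cite{FH}. Given compactness, the arguments of Section \ref{rigidity section} follow Gromov, McDuff and Eliashberg--Murphy \cite{Gromov,McDuff90,McDuff91,EM}, where the symplectic cases originate.
\end{rem}

\begin{rem}(Virtual counts)
Theorem \ref{main} is proved from scratch. Its applications in dimension eight and above use the virtual count of holomorphic spheres, in the form recalled in Theorem \ref{virtual}. In dimensions four and six the classical theory \cite{MS} suffices.
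\end{rem}

\begin{rem}(Scope)
Our results concern the open symplectic leaves. Section \ref{cone section} shows that Theorem \ref{main} fails for leaves of lower dimension. Theorem \ref{overtwisted} obstructs extension problems, and does not decide which closed manifolds are generalized complex.
\end{rem}

\section{Generalized complex structures and the modular flow}\label{modular section}

In this section we fix conventions and exhibit the function on which everything depends.

A \emph{generalized complex structure} is an orthogonal complex structure $\II$ on an exact Courant algebroid over $M$, whose $+i$-eigenbundle is involutive. If $\rho$ denotes the anchor, then $P=\rho\circ\II\circ\rho^*$ is a real Poisson structure \cite{Gualtieri,Crainic}. Where $P$ is invertible, $\II$ is a $B$-transform of a symplectic structure. By the local product theorem of \cite{Bailey}, if $M$ is connected and $P$ is invertible at one point, then it is invertible on a dense set. Until Section \ref{four section} we use only the Poisson structure.

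So let $(M,P)$ be a Poisson manifold of dimension $2n$, and put $D=\{P^n=0\}$ and $U=M\setminus D$. We write $X_f$ for the Hamiltonian vector field of $f$. The symplectic form $\omega$ on $U$ is normalized by $\iota_{X_f}\omega=-df$.

\begin{defn}\label{slow}
Let $h$ be a function on a symplectic manifold, with Hamiltonian flow $\phi_t$, and let $Y$ be an invariant subset on which the flow is complete. For $\tau>0$, we say that $h$ is \emph{$\tau$-slow} on $Y$ if
\begin{enumerate}
\item no nonconstant orbit in $Y$ has period at most $4\tau$, and
\item for some Riemannian metric, $\|d\phi_t\|\leq e^{1/4}$ at all points of $Y$ and for all $|t|\leq\tau$.
\end{enumerate}
The metric need not be complete, and need not be related to $\omega$.
\end{defn}

Choose a smooth positive density $\mu$ on $M$, and define $h:U\to\R$ by
\begin{align}\label{def h}
|\omega^n|/n!=e^h\mu.
\end{align}
Then $e^{-h}=|\langle P^n/n!,\mu\rangle|$ extends continuously to $M$, with zero set $D$. Suppose that $D$ is compact. If $M$ is not compact, we take $\mu=|\omega^n|/n!$ outside a compact neighbourhood of $D$. In either case $h^{-1}[a,b]$ is compact for $a>0$, and the sets $D\cup\{h>a\}$ form a neighbourhood basis of $D$.

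The map $f\mapsto\dvg_\mu X_f$ is a derivation of $C^\infty(M)$, because $X_f(g)+X_g(f)=0$. It is the \emph{modular vector field} $V$ \cite{Weinstein}. Embed $M$ in a Euclidean space $\R^N$ and view $V$ as a map $M\to\R^N$.

\begin{lem}\label{modular lemma}
The field $V$ has compact support and restricts to $X_h$ on $U$. If $\Lambda>0$ is an upper bound for $\|dV\|$, then $h$ is $(4\Lambda)^{-1}$-slow on $U$.
\end{lem}

\begin{proof}
Hamiltonian flows preserve $e^h\mu$. So on $U$ we have
\[
0=\dvg_{e^h\mu}X_f=V(f)+X_f(h)=V(f)-X_h(f).
\]
Thus $V=X_h$ on $U$, and $V$ vanishes outside a compact set. Its flow is complete and preserves $e^{-h}$, hence preserves $U$.

For the metric induced from $\R^N$, the covariant derivative $\nabla V$ is the tangential part of $dV$. Gronwall's inequality gives $\|d\phi_t\|\leq e^{\Lambda|t|}$, which is condition (2). Condition (1) is Yorke's bound \cite{Yorke}. Indeed, if $\gamma$ is an orbit of period $T$, then $\dot\gamma$ has mean zero in $\R^N$ and $|\ddot\gamma|\leq\Lambda|\dot\gamma|$. By Wirtinger's inequality,
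\[
\int_0^T|\dot\gamma|^2\leq\Big(\frac{T\Lambda}{2\pi}\Big)^2\int_0^T|\dot\gamma|^2.
\]
So $T\geq2\pi/\Lambda$ unless $\gamma$ is constant.
\end{proof}

\section{Barriers from slow flows}\label{barrier section}

This section belongs to symplectic geometry. Our aim is Proposition \ref{barrier}, in which the area bound depends on the ambient manifold only through $\tau$.

\subsection{Compatible metrics}

Let $g$ be an inner product on a symplectic vector space $(W,\omega)$. Write $\omega(v,w)=g(Av,w)$ and put
\[
\hat g(v,w)=g(|A|v,w),\qquad |A|=(-A^2)^{1/2}.
\]
This is the usual $\omega$-compatible metric obtained by polar decomposition. It depends smoothly on $g$ and is natural under symplectic isomorphisms.

The metrics $g$ and $\hat g$ will be very far apart near $D$. Nevertheless, bounds on distortion pass from one to the other. This is an instance of the monotonicity of the geometric mean of two forms \cite{PW}.

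\begin{lem}\label{polar}
If $c^{-1}g\leq g'\leq cg$, then $c^{-1}\hat g\leq\hat g'\leq c\hat g$.
\end{lem}

\begin{proof}
Let $|w|_{g^\vee}$ be the norm of the covector $\iota_w\omega$ with respect to $g$. We claim that $\hat g$ is the largest symmetric form $b$ satisfying
\begin{align}\label{mean}
|b(v,w)|\leq|v|_g\,|w|_{g^\vee}\qquad\text{for all }v,w.
\end{align}
In a $g$-orthonormal basis, $\hat g$ has matrix $S=|A|$, and $|w|_{g^\vee}=|Sw|$. A symmetric matrix $B$ satisfies \eqref{mean} exactly when $\|BS^{-1}\|\leq1$. This holds for $B=S$. If it holds for $B$, then the symmetric matrix $S^{-1/2}BS^{-1/2}$, being similar to $BS^{-1}$, has eigenvalues at most $1$. Hence $B\leq S$, which proves the claim.

The hypothesis gives $g'\leq cg$ and $g'^\vee\leq cg^\vee$. So $\hat g'/c$ satisfies \eqref{mean}, and $\hat g'\leq c\hat g$. The other inequality follows by symmetry.
\end{proof}

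\subsection{Monotonicity}

We need the monotonicity lemma (see \cite{Sikorav}) with a constant that depends only on a $C^0$ bound for the metric.

\begin{lem}\label{monotonicity}
Let $J$ be an almost complex structure on the open ball of radius $r$ in $(\R^{2n},\omega_0)$, compatible with $\omega_0$. Suppose that its metric satisfies $\frac12g_{\rm euc}\leq g_J\leq2g_{\rm euc}$. Let $u$ be a proper $J$-holomorphic map to the ball from a nodal Riemann surface without boundary. If $u(x)=0$ and $u$ is not constant near $x$, then $\int u^*\omega_0\geq\pi r^2/4$.
\end{lem}

\begin{proof}
Let $a(s)$ be the symplectic area of $\{|u|\leq s\}$. It equals the $g_J$-area, so it is nondecreasing and is positive for $s>0$. For almost every $s$, the set $\{|u|=s\}$ is a union of loops, of total Euclidean length $\ell(s)$. Stokes' theorem and the isoperimetric inequality for the symplectic action of a loop in $\R^{2n}$ give $a(s)\leq\ell(s)^2/4\pi$. The $g_J$-area form is at least half the Euclidean one, so the coarea formula gives $a'(s)\geq\ell(s)/2$. Thus $(\sqrt a)'\geq\sqrt\pi/2$ almost everywhere, and we integrate.
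\end{proof}

\subsection{The barrier}

Let $h$ be a function on a symplectic manifold $(U,\omega)$, and let $J$ be a compatible almost complex structure over $h^{-1}[a,b]$.

\begin{defn}
Let $u:\Sigma\to U$ be a smooth map from a compact connected nodal Riemann surface, possibly with boundary, and put $\Sigma_{a,b}=\{a<h\circ u<b\}$. We say that $u$ \emph{crosses} $(a,b)$ if
\begin{itemize}
\item $h\circ u$ takes a value $\leq a$ and a value $\geq b$,
\item $\Sigma_{a,b}$ does not meet $\partial\Sigma$, and
\item $u$ is $J$-holomorphic on $\Sigma_{a,b}$.
\end{itemize}
The \emph{area of the crossing} is $\int_{\Sigma_{a,b}}u^*\omega$.
\end{defn}

A map which crosses $(a,b)$ also crosses every subinterval.

\begin{prop}\label{barrier}
Suppose that $Y=h^{-1}[a,b]$ is compact and contains no critical point of $h$, and that $h$ is $\tau$-slow on $Y$. Then there is a compatible almost complex structure over $Y$ for which every crossing of $(a,b)$ has area at least $\pi\tau(b-a)/8$.
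\end{prop}

\begin{proof}
We shall find, about every point, a Darboux ball which has length $2\tau$ along the flow and thickness $2\tau\epsilon^2$ in $h$. A curve through its centre has area of order $\tau^2\epsilon^2$ in it. The ratio of area to thickness is then independent of $\epsilon$.

\subsubsection*{The metric}
Put $X=X_h$. The bundle $\xi=\ker dh/\R X$ over $Y$ is symplectic, with form $\omega^\xi$, and $\phi_t$ acts on it symplectically. The metric of Definition \ref{slow} induces a metric on this subquotient, for which $d\phi_t$ and its inverse have norm at most $e^{1/4}$ when $|t|\leq\tau$. Apply polar decomposition. By Lemma \ref{polar} we obtain an $\omega^\xi$-compatible metric $g^\xi$ with
\begin{align}\label{distortion}
e^{-1/2}g^\xi\leq\phi_t^*g^\xi\leq e^{1/2}g^\xi\qquad(|t|\leq\tau).
\end{align}

Choose a vector field $N$ on $Y$ with $dh(N)=1$. Put $\lambda=\iota_N\omega$, so that $\lambda(X)=1$, and let $q(v)\in\xi$ be the class of $v-dh(v)N$. Then $\omega=dh\wedge\lambda+q^*\omega^\xi$. For each $\epsilon>0$, the metric
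\begin{align}\label{metric}
g_\epsilon=\epsilon^{-2}dh^2+\epsilon^2\lambda^2+q^*g^\xi
\end{align}
is therefore compatible with $\omega$. Let $J_\epsilon$ be the corresponding almost complex structure.

\subsubsection*{The balls}
Near a point $p_0\in Y$ there are coordinates $(s,t,z)\in\R\times\R\times\R^{2n-2}$ with $t(p_0)=0$ and
\[
s=h,\qquad X=\partial_t,\qquad\omega=ds\wedge dt+\omega_0(z).
\]
The orbit segment $\phi_{[-2\tau,2\tau]}(p_0)$ is embedded, by condition (1) of Definition \ref{slow}. So, after shrinking the ranges of $s$ and $z$, the flow extends these coordinates to a chart in which $t$ runs over $|t|<3\tau/2$. In this chart $dz$ trivializes $\xi$, and $d\phi_t$ acts on $\xi$ as the identity. Moreover
\[
\lambda=dt+\alpha\,ds+\beta\cdot dz,\qquad q=dz-\nu\,ds,
\]
with smooth coefficients $\alpha,\beta,\nu$ that do not depend on $\epsilon$.

Let $p=(s_p,t_p,z_p)$ range over a small compact neighbourhood of $p_0$ in $Y$. Choose, continuously in $p$, a linear symplectic map $B_p$ of $\R^{2n-2}$ which pulls $g^\xi_p$ back to the Euclidean metric. On the ball of radius $\tau$ in $\R^{2n}$, define
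\[
\psi_{p,\epsilon}(\sigma,t,\zeta)=\big(s_p+\epsilon^2\sigma,\ t_p+t,\ z_p+\epsilon B_p\zeta\big).
\]
For small $\epsilon$ this is an embedding into the chart, and $\epsilon^{-2}\psi_{p,\epsilon}^*\omega$ is the standard symplectic form. We only use those balls whose image lies in $Y$. On these,
\[
\epsilon^{-2}\psi_{p,\epsilon}^*g_\epsilon
=d\sigma^2+\big(dt+\epsilon^2\alpha\,d\sigma+\epsilon\beta\cdot B_p\,d\zeta\big)^2
+\big|B_p\,d\zeta-\epsilon\nu\,d\sigma\big|^2_{g^\xi},
\]
where the coefficients and $g^\xi$ are evaluated at $\psi_{p,\epsilon}(\sigma,t,\zeta)$. That point is within $O(\epsilon)$ of $\phi_t(p)$. So the right side differs by $O(\epsilon)$, uniformly in $p$, from
\[
d\sigma^2+dt^2+|B_p\,d\zeta|^2_{g^\xi(\phi_t(p))}.
\]
By \eqref{distortion}, this last metric is within a factor $e^{1/2}<2$ of the Euclidean one.

Finitely many such neighbourhoods cover $Y$. Hence, for all sufficiently small $\epsilon$, every $p\in Y$ with $a+\tau\epsilon^2\leq h(p)\leq b-\tau\epsilon^2$ is the centre of a ball to which Lemma \ref{monotonicity} applies, with $r=\tau$ and symplectic form $\epsilon^{-2}\omega$. This ball lies in $\{|h-h(p)|<\tau\epsilon^2\}$.

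\subsubsection*{The count}
Fix such an $\epsilon$ for which $m=(b-a)/2\tau\epsilon^2$ is an integer, and take $J=J_\epsilon$. Let $u$ cross $(a,b)$, and put $c_j=a+(2j-1)\tau\epsilon^2$ for $j=1,\dots,m$. The set $\{h\circ u=c_j\}$ is closed, nonempty and not all of $\Sigma$. As $\Sigma$ is connected, it is not open. So it contains a point $x_j$ near which $u$ is not constant.

The balls centred at the points $u(x_j)$ lie over disjoint subintervals of $(a,b)$. Over each ball, $u$ is proper, holomorphic and has no boundary. By Lemma \ref{monotonicity}, the area of the crossing is at least
\[
m\cdot\epsilon^2\cdot\frac{\pi\tau^2}{4}=\frac{\pi\tau(b-a)}{8}.\qedhere
\]
\end{proof}

\section{Compactness and invariants}\label{compactness section}

From now on a \emph{curve} is a holomorphic map from a compact connected nodal Riemann surface, possibly with boundary. All almost complex structures are compatible with the symplectic form.

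\subsection{The compactness theorem}

We keep the notation $h$ and $\Lambda$ of Section \ref{modular section}. The following is a quantitative form of Theorem \ref{main}.

\begin{thm}\label{quantitative}
If $D$ is compact, there is an almost complex structure $J$ on $U$ such that, for all integers $1\leq k<l$, every crossing of $(k,l)$ has area at least $\pi(l-k)/64\Lambda$.
\end{thm}

\begin{proof}
The function $h$ is proper over $(0,\infty)$, so its positive regular values form an open set. This set has full measure by Sard's theorem. In each interval $(k,k+1)$, choose finitely many disjoint compact intervals of regular values, of total length at least $1/2$.

Over each of these intervals, choose $J$ by Proposition \ref{barrier}. By Lemma \ref{modular lemma} we may take $\tau=(4\Lambda)^{-1}$ every time. The preimages of the intervals form a locally finite family of disjoint compact subsets of $U$, so $J$ extends to $U$. A crossing of $(k,l)$ crosses all the chosen intervals in $(k,l)$, and the areas add.
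\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $k\geq1$ with $D\cup\{h\geq k\}\subset O$, and an integer $l>k+64\Lambda E/\pi$. Put $O'=D\cup\{h>l\}$. A curve with boundary outside $O$ which meets $M\setminus O$ and $O'$ crosses $(k,l)$, so its area exceeds $E$.
\end{proof}

\begin{defn}
An almost complex structure on $U$ is \emph{admissible} if, for all $k$ and $E$, there is an $l>k$ such that every crossing of $(k,l)$ has area greater than $E$.
\end{defn}

Admissible structures exist by Theorem \ref{quantitative}, and they satisfy the conclusion of Theorem \ref{main}. The condition depends only on $J$ near $D$, so $J$ may be prescribed outside any neighbourhood of $D$. It does not depend on $\mu$, since a change of $\mu$ alters $h$ by a bounded function.

\subsection{Gromov--Witten invariants}

Let $Z$ be a symplectic manifold with almost complex structure $J$, and let $A\in H_2(Z;\Z)$. By a \emph{cycle} we mean a proper smooth map from an oriented manifold to $Z$. Given cycles $C_1,\dots,C_k$, let $\Mbar$ be the space of stable maps of genus zero in the class $A$, with $i$-th marked point constrained to $C_i$. Assume that its virtual dimension is zero. We use the following form of the construction of \cite{FO,Pardon}.

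\begin{thm}\label{virtual}
If $\Mbar$ is compact, it has a virtual count in $\Q$. The count is $0$ if $\Mbar$ is empty, and is $\pm1$ if $\Mbar$ consists of one embedded sphere, cut out transversally. It is constant along a one-parameter family of almost complex structures and cycles for which the parametrized moduli space is compact.
\end{thm}

The references take $Z$ closed. They use this only to make the moduli space compact, since the charts are built from maps close to the given curves. See \cite{Lu} for a treatment with noncompact targets.

\begin{cor}\label{GW}
Let $(M,P)$ be closed, let $Z=U$, and suppose that $C_1$ is compact. Then the virtual count is defined for every admissible $J$. It is independent of $J$, and is unchanged under proper homotopies of the cycles.
\end{cor}

\begin{proof}
Put $E=\omega(A)$, and choose $k$ with $C_1\subset\{h\leq k\}$. For admissible $J$, all the curves lie in a compact set $\{h\leq l\}$, so $\Mbar$ is compact by Gromov's theorem. The same holds along a homotopy of the cycles.

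Let $J_0$ and $J_1$ be admissible. Choose $l<m$ such that $J_0$-crossings of $(k,l)$, and $J_1$-crossings of $(l+1,m)$, have area greater than $E$. Let $J'$ equal $J_0$ on $\{h\leq l\}$ and $J_1$ on $\{h\geq l+1\}$. Join $J_0$ to $J'$ by a path which is constant on $\{h\leq l\}$. Along it, all curves stay in $\{h\leq l\}$. Join $J'$ to $J_1$ by a path which is constant on $\{h\geq l+1\}$. Along it, all curves stay in $\{h\leq m\}$. Now apply Theorem \ref{virtual}.
\end{proof}

We call these numbers the \emph{Gromov--Witten invariants} of $(M,P)$, or of the generalized complex structure. Those with two point constraints detect degeneracy.

\begin{thm}\label{rationally connected}
Let $(M,P)$ be closed and connected. Suppose that a Gromov--Witten invariant in a class $A$, with at least two point constraints, is nonzero. Then $P$ is symplectic, and
\[
\max h-\min h\leq\tfrac{32}{\pi}\Lambda\,\omega(A).
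\]
\end{thm}

\begin{proof}
The two points lie in one component $U_0$ of $U$, and by Corollary \ref{GW} any two points of $U_0$ lie on a curve of area $\omega(A)$. If $U_0\neq M$, then $U_0$ has a limit point in $D$, and this contradicts Theorem \ref{main}.

So $U=M$, and every $J$ is admissible. Choose $J$ by Proposition \ref{barrier} over disjoint intervals of regular values which fill all but an arbitrarily small part of $[\min h,\max h]$. A curve through a maximum and a minimum of $h$ crosses all these intervals, which gives the inequality.
\end{proof}

For symplectic $M$, an inequality of this kind can also be deduced from Lemma \ref{modular lemma} by the method of \cite{HV}.

\subsection{Branes}

A Lagrangian submanifold of the symplectic locus of a generalized complex manifold supports a generalized complex brane \cite{Gualtieri}. Such branes are rigid in the usual way.

\begin{thm}
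Let $(M,P)$ be closed, and let $L\subset U$ be a closed Lagrangian submanifold with $\omega|_{\pi_2(U,L)}=0$. Then $L$ meets $\phi(L)$ for every Hamiltonian diffeomorphism $\phi$ of $M$. If the intersection is transverse, it has at least $\dim H_*(L;\Z/2)$ points.
\end{thm}

\begin{proof}
The isotopy moves $L$ within a compact subset of $U$, so we may cut off its Hamiltonian to have compact support in $U$. Choose $k$ such that $\{h<k\}$ contains $L$ and this support. Use almost complex structures which agree with a fixed admissible one on $\{h\geq k\}$.

A solution of the Floer equation, or of a continuation equation, is then holomorphic over $\{h>k\}$. Its area there is at most its energy. Its restriction to a sufficiently long rectangle has boundary in $\{h<k\}$. By admissibility, the solutions of energy at most $E$ lie in one compact subset of $U$. The hypothesis on $L$ bounds the energies and excludes bubbling. So the Floer complex of contractible chords is defined and computes $H_*(L;\Z/2)$, exactly as in the closed case \cite{Floer}.
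\end{proof}

\section{Rigidity of extensions}\label{rigidity section}

In this section we prove Theorems \ref{hartogs} and \ref{overtwisted}. Both follow from Proposition \ref{one end}, which says that a standard end of a symplectic manifold excludes all other ends on which curves are confined.

\subsection{Confining ends}

\begin{defn}
Let $Z_0$ be a closed subset, with compact frontier, of a symplectic manifold $Z$. We call $Z_0$ \emph{confining} if there is a $J$ with the following property. For each compact set $K$ and each $E$, the curves in $Z_0$ of area at most $E$ which meet $K$, and have boundary in $K$, lie in one compact set.
\end{defn}

This property is unaffected by changes to $Z$, $Z_0$ or $J$ within a compact set. To see this, enlarge $K$ to contain the changes, and choose a compactly supported function equal to $1$ on $K$. Cut each curve along a regular level of this function which avoids the nodes. The outer pieces are curves with nonempty boundary in the support of the function. For the same reason, a finite disjoint union of confining sets is confining.

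A \emph{convex end} is a half symplectization $([1,\infty)\times N,\,d(r\alpha))$ of a closed contact manifold. For a cylindrical $J$, the function $r$ is subharmonic on curves, so a convex end is confining. If $M$ is a compact Poisson manifold with convex boundary, we write $\widehat M$ for the result of attaching convex ends to it.

\begin{lem}\label{covers}
Let $M$ be a compact Poisson manifold with empty or convex boundary. Then every component of the symplectic locus of $\widehat M$ is confining, and so is every covering space of such a component.
\end{lem}

\begin{proof}
Take $J$ admissible, and cylindrical on the convex ends. Theorem \ref{main} and the maximum principle give the first statement.

Lift $J$ to a covering space, and let $K$ be a compact set there. The curves under consideration project into a fixed compact set $K'$. Cover $K'$ by finitely many small balls, such that the concentric balls of three times the radius are evenly covered. By monotonicity, a curve has a definite amount of area near each lifted ball which it meets, apart from the finitely many lifts near $K$. The lifts have bounded overlap. So each curve meets a bounded number of lifted balls. These form a connected cluster which meets $K$, and there are only finitely many such clusters.
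\end{proof}

\subsection{The Hartogs theorem}

Let $F_0$ be a connected Liouville domain of dimension $2n-2\geq2$. Let $F$ be its completion, with convex end $\{r\geq1\}$. For a closed disc $\Delta\subset\C$, put
\[
\Ext=(F\times\C)\setminus\Int(F_0\times\Delta).
\]

\begin{prop}\label{one end}
Let $Z$ be a connected symplectic manifold without boundary. Suppose that $Z=Z_0\cup\Ext$, where $Z_0$ and $\Ext$ are closed and meet along $\partial\Ext$. If $Z_0$ is confining, then it is compact.
\end{prop}

\begin{proof}
Embed $\Delta$ symplectically in a sphere $S^2$ of larger area $E$, missing a point $\infty$. Let
\[
\overline Z=Z_0\cup\big((F\times S^2)\setminus\Int(F_0\times\Delta)\big).
\]
On the second piece, let $J$ be the product of a structure on $F$, cylindrical on the end, with the complex structure of $S^2$. Extend it by a confining structure on $Z_0$.

Suppose that a closed curve enters $\{r>1\}$. By the maximum principle, $r$ is constant on it. Its projection to $F$ is then defined, and is constant because $F$ is exact. So the curve lies in a fibre $\{y\}\times S^2$. Combining this with the confining property, we see that the closed curves of area $E$ which meet a given compact subset of $\overline Z$ lie in a compact subset.

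Let $A$ be the class of a fibre, so that $\omega(A)=E$ and $c_1(A)=2$. The stable maps in the class $A$ through a given point form a compact space of virtual dimension zero. For a point in $\{r>1\}$, this space consists of the fibre alone. The fibre is cut out transversally, because its normal bundle is holomorphically trivial. So the count is $\pm1$. Move the point along a path and apply Theorem \ref{virtual}. We find that every point of $\overline Z$ lies on a curve in the class $A$.

Each such curve meets the properly embedded hypersurface $F\times\{\infty\}$, with which $A$ has intersection number $1$. So every curve through a point of $Z_0$ meets the compact set $\partial\Ext$. These curves lie in one compact set, which therefore contains $Z_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hartogs}]
The standard sphere is the case $F=\C^{n-1}$. The distinguished end of $\widehat M$ agrees with $F\times\C$ outside a compact set. After enlarging $F_0$ and $\Delta$, it contains $\Ext$ as a closed subset. Let $Z$ be the component of the symplectic locus which contains $\Ext$, and put $Z_0=Z\setminus\Int\Ext$.

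By Lemma \ref{covers}, $Z_0$ is confining, so it is compact by Proposition \ref{one end}. Thus $Z$ is both open and closed in $\widehat M$. Hence $Z=\widehat M$, and $\widehat M$ has only one end. The last assertion follows by taking for $M$ a large ball.
\end{proof}

Since the boundary must be connected, Theorem \ref{hartogs} also rules out a local connected sum. Two symplectic manifolds of dimension at least four cannot be joined by a Poisson structure on a neck which replaces a Darboux ball in each.

\subsection{Overtwisted hypersurfaces}

We use three results from contact topology.
\begin{enumerate}
\item Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure \cite{Eliashberg89,BEM}.
\item Let $W$ be a connected almost symplectic cobordism of dimension at least six, with nonempty negative and positive boundaries. Suppose that these carry contact structures in the induced homotopy classes, and that the negative boundary is connected and overtwisted. Then $W$ is a Liouville cobordism between these contact structures \cite{EM}.
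\item There is a Stein cobordism from any connected overtwisted $3$-manifold to the standard $S^3$ \cite{EH}, and no overtwisted $3$-manifold has a symplectic filling \cite{Gromov,Eliashberg90}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{overtwisted}]
Suppose that $N$ is a connected overtwisted hypersurface of contact type. Let $U_0$ be the component of the symplectic locus of $\widehat M$ which contains it. If $N$ does not separate $U_0$, we pass, as in \cite{ABW}, to the infinite cyclic cover defined by intersection with $N$, and replace $N$ by a lift. In either case $N$ now separates. Let $U_-$ be the closed side of which $N$ is the convex boundary. It is confining by Lemma \ref{covers}.

Suppose that $n\geq3$. Let $W$ be $N\times[0,1]$ with an open ball removed. We regard it as a cobordism from $N\times\{0\}$ to $S^{2n-1}\sqcup N'$, where $N'=N\times\{1\}$. Near $N\times\{0\}$ take the symplectization of $N$. Near the sphere take the symplectization of the standard contact structure, with Liouville field pointing out of $W$ and with matching orientation. Now $W$ deformation retracts onto the union of these two boundary components and an arc joining them. So the two germs extend to an almost symplectic structure on $W$. By (1), the induced almost contact structure on $N'$ is represented by a contact structure. By (2), $W$ is a Liouville cobordism.

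After rescaling $W$ and inserting a piece of symplectization, glue it to $U_-$. Attach convex ends to $S^{2n-1}$ and $N'$. The first contains a copy of $\Ext$, with $F=\C^{n-1}$. The closure $Z_0$ of the complement of $\Ext$ is confining, since up to a compact set it is the disjoint union of $U_-$ and a convex end. But $Z_0$ is not compact, which contradicts Proposition \ref{one end}.

If $n=2$, use for $W$ the cobordism to $S^3$ in (3). Proposition \ref{one end} shows that $U_-$ is compact. It is then a symplectic filling of $N$, contrary to (3).

For the last assertion, choose by (1) an overtwisted structure on $S^{2n-1}$ in the homotopy class of the standard one. The germ of its symplectization is homotopic to the standard germ through nondegenerate forms, so it extends over the ball as a nondegenerate form. A Poisson extension would have overtwisted convex boundary.
\end{proof}

\subsection{Four-manifolds}\label{four section}

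McDuff \cite{McDuff90} proved that a closed symplectic $4$-manifold containing a symplectic sphere of nonnegative square is a blow-up of a rational or ruled surface. Her theorem extends to generalized complex manifolds, because such a sphere excludes type change.

\begin{thm}\label{four}
Let $M$ be a closed connected Poisson $4$-manifold, and let $S\subset U$ be an embedded symplectic sphere. Suppose that $S\cdot S>0$, or that $S\cdot S=0$ and $P$ underlies a generalized complex structure. Then $M$ is symplectic, and hence is a blow-up of a rational or ruled surface.
\end{thm}

\begin{proof}
Blow up $S\cdot S$ points of $S$ symplectically, and replace $S$ by its proper transform. This changes nothing near $D$. Now $A=[S]$ has $A\cdot A=0$ and $c_1(A)=2$. Choose an admissible $J$ for which $S$ is holomorphic.

By positivity of intersections, a stable map in the class $A$ which meets $S$ has image $S$, and has degree one by comparing areas. It is regular, and the evaluation map is a submersion there, by automatic transversality \cite{MS}. So the invariant with one point constraint is $\pm1$ on the component $U_0$ containing $S$. Every point of $U_0$ therefore lies on a curve in the class $A$.

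Suppose that $D\neq\emptyset$. Then $U_0$ has a limit point in $D$. By Theorem \ref{main}, every neighbourhood of $D$ contains a curve in the class $A$. If we made a blow-up, this is impossible, because $A$ has intersection number $1$ with an exceptional sphere, which is a compact subset of $U$.

In the remaining case, $D$ is the complex locus of a generically symplectic generalized complex $4$-manifold. By \cite[Theorem 1]{BCD}, the structure is equivalent to a holomorphic Poisson structure on a neighbourhood $O$ of $D$. On $O\setminus D$, the form $\omega$ is then the imaginary part of a holomorphic symplectic form. The structure group reduces to $SU(2)$, so $c_1(\omega)$ vanishes on $O\setminus D$. This contradicts $c_1(A)=2$.
\end{proof}

\section{Examples}\label{examples section}

In this section we describe some cases covered by the theorems, and show that their hypotheses are needed.

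\subsection{Holomorphic Poisson manifolds}

Let $\sigma$ be a generically symplectic holomorphic Poisson structure on a compact complex manifold of dimension $2m$. Then $D$ is the zero locus of the anticanonical section $\sigma^m$, and we may take $h=-2\log|\sigma^m|$. Theorem \ref{quantitative} says that on a closed curve of area $E$ which meets a fixed compact subset of $U$,
\[
|\sigma^m|\geq c\,e^{-CE}
\]
for positive constants $c$ and $C$. No condition on $D$ is involved. The examples include $\CP^2$ with a cuspidal or nonreduced cubic, and the Hilbert schemes of points on Poisson surfaces.

The linear rate in Theorem \ref{quantitative} cannot be improved. For $P=x\,\partial_x\wedge\partial_y$ on $\R\times S^1$, take $h=-\log|x|$ near $x=0$. An annulus between two levels of $h$ is holomorphic for every $J$, and its area is proportional to the difference of the levels.

\subsection{The two sides of a sphere}

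The constant Poisson structure on $\C^{2m}$ extends holomorphically to $\CP^{2m}$, degenerating along the hyperplane at infinity. So a generalized complex structure can change type on the outside of a standard contact sphere. More generally, Cavalcanti and M\u{a}rcu\c{t} \cite{CM} showed that a symplectic structure can be made to vanish, as a Poisson structure, beyond any convex boundary. Theorem \ref{hartogs} says that nothing of the kind happens on the inside.

Theorem \ref{hartogs} fails in dimension two, where every bivector is Poisson. The case $S\cdot S=0$ of Theorem \ref{four} fails for general Poisson structures: take the product of a symplectic $S^2$ with a Poisson surface that degenerates somewhere.

\subsection{Leaves of lower dimension}\label{cone section}

The linear Poisson structure on $\mathfrak{sl}_2(\C)^*$ extends to $\CP^3$, which thus becomes a compact generalized complex manifold. The regular part of the nilpotent cone is a symplectic leaf, isomorphic to $(\R^4\setminus\{0\})/\pm1$ with its standard form.

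Suppose that the conclusion of Theorem \ref{main} held at the vertex of this leaf. Lifting $J$ to the double cover, we would find that a punctured closed ball in $\R^4\setminus\{0\}$ is confining. This contradicts Proposition \ref{one end}. So, for every choice of $J$, curves of bounded area approach the vertex.

\end{document}
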